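\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\CK}{{\sc \#Knapsack}}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{An Almost Optimal FPTAS for \#Knapsack at All Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n$ items with non-negative integer weights, let $Z(C)$ be the number of subsets of weight at most $C$. Computing $Z(C)$ is the \CK\ problem. In its integer version, item $i$ may be used up to $u_i\le U$ times.

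We give a deterministic algorithm that approximates $Z(C)$ within a factor $1+\eps$ for \emph{all capacities $C$ at once}, in $O((n/\eps)^{1+\gamma})$ time for any fixed $\gamma>0$. The exponent is optimal, since the output can have size $\Omega(n/\eps)$. Gawrychowski, Markin and Weimann [ICALP 2018] solved this task in $\tilde O(n^{2.5}\eps^{-1.5})$ time, and the best previous deterministic bound, even for one capacity, is $\tilde O(n^{2.4}\eps^{-1.4})$ [Jin, Park and Saha, 2026]. The recent almost linear algorithms are randomized and handle one capacity.

For the integer version we handle all capacities in $O((n\eps^{-1}\log(U+1))^{1+\gamma})$ time, again with the optimal exponent. One capacity takes $O((n/\eps)^{1+\gamma})$ time, independently of $U$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $W$ be a set of $n$ items with non-negative integer weights $w_1,\ldots,w_n$, and let $Z(C)$ be the number of subsets of $W$ that weigh at most $C$. The \CK\ problem, computing $Z(C)$, is \#P-hard. It does have a fully polynomial-time approximation scheme (FPTAS), that is, a deterministic $(1+\eps)$-approximation with running time polynomial in $n$ and $1/\eps$.

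The FPTAS of Gawrychowski, Markin and Weimann~\cite{GMW} returns more than a number. It returns a step function with $O(n/\eps)$ steps that approximates the whole function $Z$. One binary search in this table answers any capacity, or finds a threshold with approximately a prescribed number of subsets below it. We show that the table can be computed in time almost linear in its worst-case size.

\paragraph{Approximately counting knapsack solutions.}
The first fully polynomial randomized scheme is due to Morris and Sinclair~\cite{MS}. Dyer~\cite{Dyer} reached $\tilde O(n^{2.5}+n^2\eps^{-2})$ time by rounding and sampling, and Feng and Jin~\cite{FJ} reached $\tilde O(n^{1.5}\eps^{-2})$. Very recently, Jin, Park and Saha~\cite{JPSrand} obtained $\tilde O(n\eps^{-2})$ using exponential tilting, and Chen, Ma, Mao and Zhang~\cite{CMMZ} obtained $O(n+\eps^{-1-\gamma})$. These bounds are for one capacity. Paying the last of them for every step of the table would cost more than $n^2\eps^{-1}+n\eps^{-2}$.

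Deterministic schemes began with the $\tilde O(n^3\eps^{-1})$ algorithms of Gopalan et al.~\cite{GKMSVV} and \v{S}tefankovi\v{c} et al.~\cite{SVV}. Gawrychowski et al.~\cite{GMW} used divide and conquer to get $\tilde O(n^{2.5}\eps^{-1.5})$ time and $O(n^{1.5}\eps^{-1.5})$ space. Jin, Park and Saha~\cite{JPSdet} improved the time to $\tilde O(n^{2.4}\eps^{-1.4})$, and asked whether a deterministic scheme can be quadratic or subquadratic in $n$.

\paragraph{Approximately counting integer knapsack solutions.}
Here each item has a multiplicity $u_i\le U$, and $Z(C)$ counts the integer vectors $x$ with $0\le x_i\le u_i$ and $\sum_i x_iw_i\le C$. Dyer~\cite{Dyer} gave a randomized $O(n^5+n^4\eps^{-2})$ algorithm. The deterministic bounds of~\cite{GKMSVV,Halman,GMW} all grow with $U$. Halman's~\cite{Halman} is $\tilde O(n^3\eps^{-1}\log^2U)$, and that of Gawrychowski et al.\ is $\tilde O(n^{2.5}\eps^{-1.5}\log^2U)$.

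\paragraph{Our results.}
As in earlier work, arithmetic on input numbers takes constant time. Precisely, we use a word RAM with multiplication and division, in which a word holds an input number or $\log(n/\eps)$ bits. Counts are returned in floating point. The weights may be arbitrarily large, and they do not appear in our bounds.

\begin{theorem}\label{thm:main}
For every fixed $\gamma>0$ there is a deterministic algorithm that, in $O((n/\eps)^{1+\gamma})$ time and space, outputs a step function $\tilde Z$ with $O(n/\eps)$ steps such that $Z(C)\le\tilde Z(C)\le(1+\eps)Z(C)$ for every capacity $C$.
\end{theorem}

\begin{theorem}\label{thm:int}
For every fixed $\gamma>0$, integer knapsack solutions can be counted deterministically within a factor $1+\eps$ for all capacities in $O((n\eps^{-1}\log(U+1))^{1+\gamma})$ time and space, and for one given capacity in $O((n/\eps)^{1+\gamma})$ time and space.
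\end{theorem}

Both bounds for all capacities are optimal up to $\gamma$. Take $u_i=U$ and $w_i=(U+1)^{i-1}$, so that $Z(C)=C+1$ for $0\le C<P=(U+1)^n$. In this range $\tilde Z(C')>\tilde Z(C)$ whenever $C'+1>(1+\eps)(C+1)$. For $\eps\ge P^{-1/2}$ this forces $\Omega(n\eps^{-1}\log(U+1))$ steps between $\sqrt P$ and $P$. We do not know whether the factor $(n/\eps)^\gamma$ can be made polylogarithmic. The lower bound does not apply to a single capacity, for which the randomized algorithm of~\cite{CMMZ} is faster than Theorem~\ref{thm:main}.

The algorithm of~\cite{GMW} convolves long tables with each other, and it accumulates error over $n$ sparsifications. We avoid both costs. We set aside a \emph{reserve} of items, few of which occur in a typical solution, and which smooth out the contribution of all other items. The other items are cut into a few blocks, each smoothed by its predecessors. A block can then be replaced by polylogarithmically many points with the same low moments. One replacement is valid only in a window of capacities, but a single pass prepares the replacements for all windows.

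Several ingredients come from earlier work. We use the sum approximations of~\cite{GMW} and the tilting of~\cite{JPSrand}. Closest to our reserve is the decomposition of Chen et al.~\cite{CMMZ} into a low-rank core and rarely used exceptional items. They find it by sampling, lattice reduction and the sign compression of~\cite{FT}. Such decompositions go back to Arak (see~\cite{EGZ}) and to inverse Littlewood--Offord theory~\cite{TV,NV}. We also borrow moment matching for sums of indicators~\cite{DP}, repeated Carath\'eodory reduction~\cite{LL}, and the determinant potential of online row sampling~\cite{CMP}. What we add is a deterministic construction of the reserve, the replacement of blocks, and the sharing of work among capacities.

Section~\ref{sec:apx} defines approximation around a tilt and develops its properties. Section~\ref{sec:few} counts solutions that use few items. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:int} proves Theorem~\ref{thm:int}.

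\section{Approximation of a Function Around a Tilt}\label{sec:apx}

We allow multiplicities from the start. Items of weight zero only scale $Z$, so we assume $w_i,u_i\ge1$. We also assume $\eps\le1/10$, and note that a ratio of $1+O(\eps)$ suffices.

Fix $\gamma=1/h$ for a large integer constant $h$. Let $N=2^L$, where $L$ is the least multiple of $h^2$ for which $N$ exceeds $\sum_iu_i$, $1/\eps$, and a sufficiently large constant depending on $\gamma$. We write $a\lesssim b$ if $a\le N^{c\gamma}b$ for an \emph{absolute} constant $c$. Thus $L^{O_\gamma(1)}\lesssim1$. Since $h$ is large, each quantity that we show to be $\lesssim1$ is at most $N^{1/10}$. A quantity is \emph{negligible} if it is $2^{-\Omega(L^2)}$.

Weights and their integer combinations are stored exactly. Counts are stored with $O(L^2)$-bit mantissas. Adding and multiplying non-negative numbers then causes negligible relative error, which we ignore. The two steps that need more care are discussed in Section~\ref{sec:blocks}.

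Our functions are finitely supported on the non-negative integers and are stored as sorted lists of their non-zero values. Let $|f|$ be the length of this list, let $f^\le(x)=\sum_{y\le x}f(y)$, and let $f|_w(x)=f(x-w)$. For $S\subseteq W$, let $k_S(x)$ be the number of vectors $(x_i)_{i\in S}$ with $0\le x_i\le u_i$ and weight exactly $x$. Then $Z=k_W^\le$, and $k_{S\cup S'}$ is the convolution $k_S*k_{S'}$ for disjoint $S,S'$.

\begin{definition}[sum approximation~\cite{GMW}]
For $f,F\ge0$, we call $F$ an \emph{$\alpha$-sum approximation} of $f$ if $f^\le\le F^\le\le\alpha f^\le$ everywhere.
\end{definition}

Suppose that $F$ and $G$ are $\alpha$- and $\beta$-sum approximations of $f$ and $g$. Then $F|_w$, $F+G$ and $F*G$ are sum approximations of $f|_w$, $f+g$ and $f*g$ with ratios $\alpha$, $\max\{\alpha,\beta\}$ and $\alpha\beta$~\cite{GMW}. The last claim follows from $(F*G)^\le=F*G^\le$ and $F*g^\le=F^\le*g$. Shifts and sums take linear time, and a convolution takes $\tilde O(|F||G|)$ time.

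\paragraph{Sparsification.}
The \emph{spread} of $f\ge0$ is $\spr(f)=\ln(\sum_xf(x)/f(x_0))$, where $x_0$ is the first point of its support. Spreads add under convolution, and a $2$-sum approximation of $f$ has spread at most $\spr(f)+1$. To \emph{sparsify} $f$ with parameter $\delta\le1$, cut its list greedily into runs on which $f^\le$ grows by a factor of at most $1+\delta$, and move the mass of each run to its first point. In linear time this gives a $(1+\delta)$-sum approximation of length $O(1+\spr(f)/\delta)$.

\paragraph{Tilting.}
For a \emph{tilt} $\lambda\ge0$ and a real-valued $f$, let
\[
M_f(\lambda)=\sum_xf(x)e^{-\lambda x},\qquad
\|f\|_\lambda=\max_y\Big|\sum_{x\le y}f(x)e^{-\lambda x}\Big|.
\]
Then $|M_f(\lambda)|\le\|f\|_\lambda$, and summation by parts gives
\begin{equation}\label{eq:parts}
|f^\le(C)|\le2e^{\lambda C}\|f\|_\lambda .
\end{equation}
We abbreviate $M_S=M_{k_S}$ and $\Phi_\lambda(C)=e^{\lambda C}M_W(\lambda)$. Given $\lambda$, let $X_i\in\{0,\ldots,u_i\}$ be independent, with $\Pr[X_i=x]$ proportional to $e^{-\lambda w_ix}$. Note that $\Pr[X_i\ge x]\le e^{-\lambda w_ix}$. The distribution of $\sum_{i\in S}w_iX_i$ is $\mu_S(x)=k_S(x)e^{-\lambda x}/M_S(\lambda)$.

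The Chernoff bound $Z(C)\le\Phi_\lambda(C)$ is tight up to a polynomial factor. For unit multiplicities this appears in~\cite{JPSrand,CMMZ}, and we follow the proof in~\cite{CMMZ}.

\begin{lemma}\label{lem:chernoff}
For every $C\ge0$ there is a $\lambda\ge0$ with $\Phi_\lambda(C)\le4N\,Z(C)$.
\end{lemma}
\begin{proof}
If $\mu_W^\le(C)\ge1/2$ at $\lambda=0$, take $\lambda=0$. Otherwise, by continuity, some $\lambda$ has $\mu_W^\le(C)=1/2$, so the indicator of $\sum_i w_iX_i\le C$ has variance $1/4$.

Fix all coordinates except the $i$-th. The conditional variance of the indicator is zero unless some value $X_i=a$ is feasible and $a+1\le u_i$ is not. This happens for at most $Z(C)$ settings of the other coordinates. The conditional variance is then at most $\Pr[X_i>a]\le u_i\Pr[X_i=a+1]$, and an infeasible vector has probability at most $1/\Phi_\lambda(C)$. The Efron--Stein inequality now gives $1/4\le\sum_iu_iZ(C)/\Phi_\lambda(C)$.
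\end{proof}

\begin{definition}[approximation around a tilt]
A \emph{$\lambda$-approximation} is a $(1+\eps)$-sum approximation of some $f\ge0$ with $\|f-k_W\|_\lambda\le N^{-4}M_W(\lambda)$. A finite set of tilts is \emph{complete} if for every integer $0\le C\le\sum_iu_iw_i$ it contains a $\lambda$ with $\Phi_\lambda(C)\le N^2Z(C)/8$.
\end{definition}

\begin{lemma}[stitching]\label{lem:stitch}
Given a $\lambda$-approximation for each $\lambda$ in a complete set, we can compute a $(1+O(\eps))$-sum approximation of $k_W$ in time $\lesssim$ their total length.
\end{lemma}
\begin{proof}
Let $F$ be one of the $\lambda$-approximations, and let $f$ be as in the definition. As $e^{-\lambda x}$ is non-increasing, $M_f\le M_F\le(1+\eps)M_f$, so $M_F(\lambda)$ is within a factor $2$ of $M_W(\lambda)$. For each $x$ in the support of $F$, \emph{accept} the pair $(x,F^\le(x))$ if $F^\le(x)\ge N^{-2}e^{\lambda x}M_F(\lambda)$.

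By~\eqref{eq:parts}, $|f^\le(x)-Z(x)|\le2N^{-4}\Phi_\lambda(x)$ for every $x$. For an accepted pair this is at most $8N^{-2}f^\le(x)$, and therefore $F^\le(x)\le(1+O(\eps))Z(x)$. Conversely, take a capacity $C\le\sum_iu_iw_i$ and the tilt that completeness provides. Then
\[
F^\le(C)\ge(1-\eps)Z(C)\ge2N^{-2}e^{\lambda C}M_F(\lambda),
\]
so the last support point $x\le C$ is accepted, with value $F^\le(C)$. Hence the largest accepted value at a point $x\le C$ is $(1\pm O(\eps))Z(C)$. This extends to larger $C$, where $Z$ is constant. We sort the accepted pairs, take running maxima, and divide by $1-\eps$.
\end{proof}

\paragraph{Fourier estimates.}
Let $\ee(x)=e^{2\pi\sqrt{-1}\,x}$ and $\hat\mu(\theta)=\sum_x\mu(x)\ee(\theta x)$. For a real $x$, let $\|x\|$ be its distance to the nearest integer, and let $\psi(x)=1-\cos2\pi x$. We have $\psi(x)\ge8\|x\|^2$ and $\psi(x+y)\le2\psi(x)+2\psi(y)$.

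A list of numbers is \emph{$\tau$-dissociated} if each of its non-trivial combinations with coefficients in $\{-1,0,1\}$ has absolute value at least $\tau$. The next lemma is the classical Riesz product argument.

\begin{lemma}\label{lem:riesz}
Let $\tau>0$ and $0<c\le1$, and let $G_1,\ldots,G_q$ be $\tau$-dissociated lists of length $d$. If a distribution $\mu$ satisfies
$|\hat\mu(\theta)|\le\frac1q\sum_{s}\exp(-c\sum_{g\in G_s}\psi(\theta g))$
for all $\theta$, then every interval of length $\tau$ has probability at most $2e^{-cd/2}$.
\end{lemma}
\begin{proof}
Let $K$ be the Fej\'er density, for which $\int K(\theta)\ee(\theta x)\,d\theta=\max\{0,1-|x|/\tau\}$. The right side is at least $1/2$ for $|x|\le\tau/2$, so the probability in question is at most $2\int K|\hat\mu|$. By convexity,
\[
\exp\Big(-c\sum_{g\in G_s}\psi(\theta g)\Big)\le e^{-cd}\prod_{g\in G_s}(\cosh c+\sinh c\cdot\cos2\pi\theta g).
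\]
Expand the product into exponentials. Every non-constant term has frequency at least $\tau$ in absolute value, so it integrates to zero against $K$. What remains is $(e^{-c}\cosh c)^d\le e^{-cd/2}$.
\end{proof}

The usual passage from Fourier transforms to prefix sums loses the logarithm of the largest weight. We avoid this loss by counting the occupied scales, in the manner of a lemma of Goemans (see~\cite{Radzik}).

\begin{lemma}\label{lem:invert}
Let $\sigma$ be a real function on the support of $k_W$ with $\sum_x|\sigma(x)|\le3$, and let $T>0$. Suppose that $|\hat\sigma(\theta)|\le N^{-10}$ for $|\theta|\le T$, and that $\sum_{|x-y|\le N^{10}/T}|\sigma(x)|\le3N^{-10}$ for every $y\in\mathbb Z+\frac12$. Then $|\sigma^\le|\le N^{-7}$ everywhere.
\end{lemma}
\begin{proof}
Fix $y\in\mathbb Z+\frac12$. Let $J$ be the set of values $\lfloor\log_2|y-x|\rfloor$ for $x$ in the support. Taking every second element of $J$ gives $s\ge|J|/2$ numbers $|y-x|$, each more than twice the previous one. Their $2^s$ subset sums are distinct, and each is an integer combination of $y,w_1,\ldots,w_n$ with coefficients bounded by $sN$. So $2^s\le(2sN+1)^{n+1}$, which gives $|J|=O(NL)\le N^2$. Define
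\[
\Theta=(0,T]\cap\bigcup_{j\in J}[N^{-10}2^{-j-1},N^{10}2^{-j}],\qquad
I(z)=\frac2\pi\int_\Theta\frac{\sin2\pi\theta z}{\theta}\,d\theta .
\]
With $(0,\infty)$ in place of $\Theta$, the last expression equals $\sign(z)$. With any interval in place of $\Theta$ it is $O(1)$, and it is $O(N^{-10})$ if the interval avoids $(N^{-10}/|z|,N^{10}/|z|)$. Both $\Theta$ and its complement consist of $O(N^2)$ intervals. So for $x$ in the support we always have $I(y-x)=O(N^2)$, and we have $I(y-x)=\sign(y-x)+O(N^{-8})$ if $|y-x|>N^{10}/T$. It follows that
\[
2\sigma^\le(y)=\hat\sigma(0)+\sum_x\sigma(x)\sign(y-x)=\sum_x\sigma(x)I(y-x)+O(N^{-8}).
\]
The last sum has absolute value at most $\int_\Theta|\hat\sigma(\theta)|\,d\theta/\theta=O(N^{-10}|J|L)=O(N^{-8}L)$.
\end{proof}

\section{The Algorithm for Solutions with Few Items}\label{sec:few}

Define $k_{S,r}$ like $k_S$, but count only vectors with at most $r$ non-zero coordinates. Inserting the items one at a time would compound $|S|$ errors. We use a shallow circuit instead.

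\begin{lemma}\label{lem:few}
For $S\neq\emptyset$ and $r\ge1$, a $(1+\eps/3)$-sum approximation of $k_{S,r}$ can be computed in $O(|S|r^3L^3/\eps)$ time. Its spread is $O(rL)$ and its length is $O(r^2L^2/\eps)$.
\end{lemma}
\begin{proof}
Number the items of $S$, and let $f_{i,j}=k_{\{1,\ldots,i\},j}$. Then $f_{i,0}=k_\emptyset$. Classifying vectors by their last non-zero coordinate gives
\[
f_{i,j}=k_\emptyset+\sum_{l\le i}\ \sum_{x=1}^{u_l}f_{l-1,j-1}|_{xw_l}.
\]
Each inner sum takes $O(L)$ shifts and additions by repeated doubling. For fixed $j$ the outer sums are the prefix sums of one sequence, so a balanced tree computes them all with $O(|S|L)$ additions in depth $O(L)$. Altogether we have a circuit of shifts and additions with $O(|S|rL)$ gates and depth $O(rL)$.

Evaluate it, sparsifying after each gate with parameter $\Theta(\eps/(rL))$. Ratios multiply only along paths, so the final ratio is at most $1+\eps/3$. The exact function at each gate is integer-valued with total at most $(N+1)^r$, so it has spread $O(rL)$. Every list therefore has length $O(r^2L^2/\eps)$.
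\end{proof}

\section{The Algorithm for Counting Knapsack Solutions}\label{sec:main}

This section proves the following lemma.

\begin{lemma}\label{lem:main}
A $(1+O(\eps))$-sum approximation of $k_W$ can be computed deterministically in time $\lesssim n/\eps$.
\end{lemma}

For unit multiplicities, $N=O_\gamma(n/\eps)$ and $\spr(k_W)\le n$. Theorem~\ref{thm:main} thus follows by sparsifying once more and rescaling $\gamma$ and $\eps$.

\subsection{Regimes}\label{sec:regimes}

Let $H=10L$. A \emph{regime} is an interval of tilts $[\lambda_0,(1+1/H)\lambda_0]$. Within a regime we \emph{cap} each $u_i$ at $\lfloor H/(\lambda_0w_i)\rfloor$ and discard the items whose multiplicity becomes zero. The symbols $u_i,X_i,k_S,\mu_S$ then refer to the capped items, while $k_W$, $M_W$ and $\Phi$ still refer to the input. For each surviving item let
\[
p_i=e^{-\lambda_0w_i},\qquad \ell_i=\min\{u_i,1/(\lambda_0w_i)\},\qquad v_i=\max\{1,\lfloor\ell_i/2\rfloor\}.
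\]
Then $\ell_i\le4v_i$, and throughout the regime
\begin{equation}\label{eq:item}
\lambda_0u_iw_i\le H,\qquad u_i\le4Hv_i,\qquad\Pr[X_i\ne0]\le p_i .
\end{equation}
The \emph{directions} of item $i$ are the numbers $2^jw_i$ with $1\le2^j\le v_i$. There are at most $\min\{L,u_i\}$ of them, and for unit multiplicities the only one is $w_i$.

\begin{lemma}\label{lem:item}
There is an absolute constant $0<c_0\le1$ such that, throughout the regime, $|\hat\mu_{\{i\}}(\theta)|\le\exp(-3c_0p_i\psi(\theta g))$ for every $\theta$ and every direction $g$ of $i$.
\end{lemma}
\begin{proof}
Drop the index $i$, and let $X'$ be an independent copy of $X$. The normalizing sum of $X$ is at most $1+\ell\le5v$. If $\ell\ge2$, each value in $\{0,\ldots,2v\}$ has probability at least $e^{-2}/(5v)$. If $\ell<2$, then $v=1$ and $\Pr[X=1,X'=0]\ge e^{-\lambda w}/25\ge p/(25e)$. In both cases $\Pr[X-X'=b]=\Omega(p/v)$ for $1\le b\le v$.

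Write $g=aw$ with $a\le v$. Summing $\psi(\theta g)\le2\psi(b\theta w)+2\psi((a-b)\theta w)$ over $0\le b\le v$ gives $v\psi(\theta g)\le6\sum_{b=1}^v\psi(b\theta w)$. Hence $1-|\hat\mu_{\{i\}}(\theta)|^2=\E\,\psi(\theta w(X-X'))=\Omega(p\,\psi(\theta g))$.
\end{proof}

Set $d=\lceil44L/c_0\rceil$, so that the bound of Lemma~\ref{lem:riesz} with $c=c_0$ is at most $N^{-21}$.

Sort the input by weight and cut it into \emph{classes}. Each class starts at the lightest remaining weight $w$, its \emph{leader}, and contains all remaining weights below $2w$. For each leader $w$ we create the $O(L^2)$ regimes with
\[
\lambda_0=2^j(1+l/H)/w,\qquad j,l\in\mathbb Z,\quad 1/(2N)\le2^j\le L,\quad0\le l<H .
\]
Together they cover $\Lambda=\bigcup_i[1/(Nw_i),L/w_i]$.

In a regime, consider the $d+2L$ heaviest classes that have a surviving item, or all such classes if there are fewer. Their surviving items are \emph{active}, and the items in lighter classes are \emph{light}. Let $A$ be the set of active items, let $m=|A|$, and let $\Pi=\prod_{i\text{ light}}(u_i+1)$. The \emph{grid} of the regime consists of $\lceil\sqrt m\rceil+1$ equally spaced tilts, including both endpoints.

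\begin{lemma}\label{lem:regimes}
\emph{(a)} Each regime has $m\ge1$, and the sum of $m$ over all regimes is $O(nL^3)$.
\emph{(b)} Throughout each regime, $\|\Pi k_A-k_W\|_\lambda\le N^{-8}M_W(\lambda)$.
\emph{(c)} The union of the grids is complete.
\end{lemma}
\begin{proof}
(a) The leader $w$ that created a regime satisfies $1/(2N)\le\lambda_0w\le H$. Successive leaders at least double, so at most $2L$ leaders lie in $[w,H/\lambda_0]$, and $w$ is active. The active classes are consecutive. An item can therefore be active only in the regimes created by the $O(L)$ classes nearest to its own.

(b) Capping removes vectors of total probability at most $ne^{-H}\le N^{-9}$. If there are no light items we are done. Otherwise let $g_1<\cdots<g_{d+2L}$ be the active leaders. Every vector of light items weighs at most $\tau=Ng_1$. The leaders $g_{L+1},\ldots,g_{L+d}$ lie in $[\tau,1/\lambda_0]$ and at least double at each step. So they are $\tau$-dissociated, they have $p_i\ge1/e$, and $\lambda\tau\le2^{2-d}\le N^{-21}$. In particular, capping does not affect light items.

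By Lemmas~\ref{lem:item} and~\ref{lem:riesz}, $\mu_A$ gives probability at most $N^{-21}$ to each interval of length $\tau$. Hence $\|k_A|_x-k_A\|_\lambda\le(\lambda x+N^{-21})M_A(\lambda)$ for $0\le x\le\tau$. Sum this over the weights $x$ of the $\Pi$ light vectors, and use $\Pi M_A(\lambda)\le e^{\lambda\tau}M_W(\lambda)$.

(c) Fix $C\le\sum_iu_iw_i$ and take $\lambda$ from Lemma~\ref{lem:chernoff}. We first move $\lambda$ into $\Lambda$. If $\lambda<\min\Lambda$, raise it to $\min\Lambda$. Afterwards $\lambda C\le1$, so $\Phi_\lambda(C)$ has grown by a factor of at most $e$. Otherwise lower it to the largest $\lambda'\in\Lambda$ with $\lambda'\le\lambda$. If $\lambda'\ne\lambda$, each item has $\lambda w_i<1/N$ or $\lambda'w_i\ge L$, so $M_W$ grows by a factor of at most $e(1-e^{-L})^{-n}\le e^2$. Thus some regime contains a tilt with $\Phi_\lambda(C)=O(N)Z(C)$.

On this regime, by (b), $\ln\Phi_\lambda(C)$ is within $1$ of $\lambda C+\ln(\Pi M_A(\lambda))$. The second derivative of the latter function is the variance of $\mu_A$, which is at most $m(H/\lambda_0)^2$. Its minimum is at an endpoint or at a stationary point, and the grid spacing is at most $\lambda_0/(H\sqrt m)$. So some grid point is within $1/2$ of the minimum, and there $\Phi_\lambda(C)=O(N)Z(C)$.
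\end{proof}

From now on we fix one regime. Our goal is a $\lambda$-approximation for each tilt of its grid, in total time $\lesssim m/\eps$.

\subsection{The reserve}\label{sec:reserve}

Let $R_0=N^{\gamma^2}$ and $R=hR_0^h=hN^\gamma$. For a list $G$, let $\dist(a,G)$ be the distance from $a$ to the nearest $\{-1,0,1\}$-combination of $G$. We use two known deterministic algorithms.
\begin{itemize}
\item Given $x\in\mathbb Z^k$, the algorithm of Frank and Tardos~\cite{FT} finds an integer vector $\bar x$ of $(k+L)^{O(1)}$ bits such that $\sign(z\cdot\bar x)=\sign(z\cdot x)$ for all integer $z$ with $\|z\|_1<N$. It uses $(k+L)^{O(1)}$ operations; see~\cite[Section 2.3]{CMMZ} for a word RAM version.
\item For every fixed $\eta>0$, the closest vector problem in lattices of rank $k$ can be approximated within a factor $O(2^{\eta k})$ in polynomial time. Schnorr's block reduction~\cite{Schnorr} gives this for the shortest vector problem, and an $\alpha$-approximation for shortest vectors yields an $\alpha^2\sqrt k$-approximation for closest vectors~\cite{DH}.
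\end{itemize}

\begin{lemma}\label{lem:relation}
Given a positive integer $a$ and a list $G$ of $k\le d$ positive integers, we can find in time $\lesssim1$ an integer vector $c$ with $\|c\|_1\le R_0$ and $|a-c\cdot G|\le R_0\dist(a,G)$.
\end{lemma}
\begin{proof}
An inequality $|x|\le R_0|x'|$ is determined by the signs of $R_0x'\pm x$. So the set of valid outputs is determined by the signs of $z\cdot(a,G)$ for integer $z$ with $\|z\|_1<N$. By~\cite{FT} we may therefore assume that all numbers have $L^{O(1)}$ bits.

For $s=1/R_0$ and for every power of two $1\le s\le2a$, approximate the vector closest to $(0,a/s)$ in the lattice $\{(c,c\cdot G/s):c\in\mathbb Z^k\}$. Since $k=O(L)$, we can choose $\eta$ so that the approximation factor is at most $R_0/(2k+2)$. Among the resulting vectors with $\|c\|_1\le R_0$, return one that minimizes $|a-c\cdot G|$.

Consider the smallest $s\ge\dist(a,G)$ that we try. The target is within distance $\sqrt{k+1}$ of the lattice, so this run gives $\|c\|_1\le R_0$ and $|a-c\cdot G|\le R_0s/2$. If $\dist(a,G)\ge1$, then $s\le2\dist(a,G)$. Otherwise $s=1/R_0$, and the integer $a-c\cdot G$ is zero.
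\end{proof}

\begin{lemma}\label{lem:greedy}
Given a list $P$ of positive integers, we can find in time $\lesssim1+|P|$ a sublist $G$ of length at most $d$, a \emph{scale} $\tau\ge0$, and for each $a\in P$ an integer vector $c$ with $\|c\|_1\le R_0$ and $|a-c\cdot G|\le R_0\tau$. If $\tau>0$, then $G$ has length $d$ and is $\tau$-dissociated.
\end{lemma}
\begin{proof}
If $P$ is empty, return the empty list and $\tau=0$. Otherwise start with $G$ empty. In step $j=1,\ldots,d$, apply Lemma~\ref{lem:relation} to every $a\in P$, and let $R_0\tau_j$ be the largest residual $|a-c\cdot G|$. If it is zero, stop. If not, append to $G$ an element $g_j$ that attains it. Return $\tau=\min_j\tau_j$, together with the vectors from the step attaining this minimum. A $\{-1,0,1\}$-combination whose last non-zero coefficient is on $g_j$ has absolute value at least $\dist(g_j,(g_1,\ldots,g_{j-1}))\ge\tau_j$.
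\end{proof}

We now construct the reserve $E$. At every relevant frequency, either $\hat\mu_E$ is negligible, or the phases of all other items are small and depend linearly on a few parameters.

\begin{lemma}[reserve]\label{lem:reserve}
In time $\lesssim m$ we can find a set $E\subseteq A$ with $\sum_{i\in E}p_i\lesssim1$, a number $T>0$, and vectors $y_i\in\R^D$ for $i\in A\setminus E$. Here $D=O(L^2)$, $\|y_i\|_1\le2R$, and the last coordinate of $y_i$ is $\lambda_0w_i$. Throughout the regime the following hold.
\begin{enumerate}
\item[(a)] For every $y\in\mathbb Z+\frac12$, $\mu_E$ gives probability at most $N^{-10}$ to $[y-N^{10}/T,\,y+N^{10}/T]$.
\item[(b)] For every $|\theta|\le T$, either $|\hat\mu_E(\theta)|$ is negligible, or there is a $\phi\in[-1,1]^D$ such that $\phi\cdot y_i\equiv\theta w_i\pmod1$ and $v_i|\phi\cdot y_i|\le1/R$ for all $i\in A\setminus E$.
\end{enumerate}
\end{lemma}
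\begin{proof}
Split $A$ into at most $H+1$ groups according to $\lfloor\lambda_0w_i\rfloor$. We treat each group separately. Let $p$ be the smallest $p_i$ in the group, so that $p\le p_i\le ep$, and let $q=\lceil R^5/p\rceil$.

\emph{The tree.} Put the directions of the group, at most $N$ in number, at the leaves of a tree of height $h$ and degree at most $N^\gamma$. Each internal node applies Lemma~\ref{lem:greedy} to the concatenated lists of its children and stores the result. Let $\tau^*$ be the largest scale in the tree. By induction on $j$, each direction below a node of height $j$ is within $jR_0^j\tau^*$ of an integer combination of the node's list with $\|c\|_1\le R_0^j$. So, for the list $G$ at the root, every direction $a$ in the tree has a representation
\begin{equation}\label{eq:rep}
a=c\cdot G+\rho,\qquad\|c\|_1\le R,\qquad|\rho|\le R\tau^* .
\end{equation}

\emph{The rounds.} In one \emph{round} we take the list at the root and the list at a node of scale $\tau^*$. We move the items that own these directions into $E$, delete all directions of those items, and recompute the affected nodes. The \emph{scale of the round} is the value of $\tau^*$ at its start. We perform $2q+1$ rounds. A group that runs out of items stops there and plays no further role.

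Each group adds $O(qd)$ items to $E$, and hence $O(R^5d)$ to $\sum_{i\in E}p_i$. Computing a node takes time $\lesssim1$, and deleting an item affects at most $hL$ nodes. The total time is thus $\lesssim m$.

\emph{The vectors.} Sort the rounds of a group by scale. Call the lowest $q+1$ \emph{fine} and the other $q$ \emph{coarse}, and define the scale of the group as the median. Let $\tau$ be the largest scale of a group, or $0$ if all groups ran out. Put $T=1/(8R^2\tau)$ if $\tau>0$, and $T=4N^{10}$ otherwise.

In each group, replay the process up to the start of the chronologically last fine round. Call the directions in the tree at that moment \emph{late}. They include the root list $G$ and all directions of the group's items outside $E$. For each such item compute the representation $w_i=c_i\cdot G+\rho_i$ of~\eqref{eq:rep}, and set
\[
y_i=(c_i,\ T\rho_i,\ \lambda_0w_i).
\]
Different groups use disjoint coordinates for $c_i$. So $D=O(Hd)$ and $\|y_i\|_1\le R+1+H\le2R$.

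\emph{Proof of (a).} If $\tau=0$, the interval contains no integer. Otherwise the coarse rounds of a group of scale $\tau$ provide $\tau$-dissociated lists $G_1,\ldots,G_q$ of length $d$, owned by disjoint sets of items of $E$. An item owns at most $L$ directions, and $p/L\ge1/q$. So Lemma~\ref{lem:item} gives
\[
|\hat\mu_E(\theta)|\le\prod_{s=1}^q\exp\Big(-\frac{c_0}{q}\sum_{g\in G_s}\psi(\theta g)\Big).
\]
By the inequality of arithmetic and geometric means, Lemma~\ref{lem:riesz} applies. The interval in (a) is covered by $N^{11}$ intervals of length $\tau$, each of probability at most $N^{-21}$.

\emph{Proof of (b).} Let $|\theta|\le T$. Suppose first that some late direction $a$ has $\|\theta a\|>1/(4R)$. It was in the tree during the $q$ earlier fine rounds of its group, and in each of them~\eqref{eq:rep} holds with $|\theta\rho|\le1/(8R)$. Each of these rounds therefore reserved an item with a direction $g$ such that $\|\theta g\|\ge1/(8R^2)$. By Lemma~\ref{lem:item}, $|\hat\mu_E(\theta)|\le\exp(-\Omega(qp/R^4))\le e^{-\Omega(R)}$, which is negligible.

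Suppose now that $\|\theta a\|\le1/(4R)$ for all late directions $a$. Let $\phi_g$ be the representative of $\theta g$ modulo $1$ that is nearest to zero, for each $g$ in the chosen root lists. Put $\phi=((\phi_g)_g,\theta/T,0)$. Then $\phi\cdot y_i\equiv\theta w_i\pmod 1$ and $|\phi\cdot y_i|\le1/4+1/(8R)<1/2$, so $|\phi\cdot y_i|=\|\theta w_i\|$. All directions of $i$ are late, and $\|2x\|=2\|x\|$ whenever $\|x\|\le1/4$. By induction, $2^j\|\theta w_i\|=\|2^j\theta w_i\|\le1/(4R)$ for all $2^j\le v_i$. The largest such $2^j$ exceeds $v_i/2$, which gives the claim.
\end{proof}

\subsection{The blocks}\label{sec:blocks}

Let $z_i=\sqrt{p_i}\,v_iy_i$. We scan $A\setminus E$ in any order and cut it into blocks $B_1,\ldots,B_b$. When $B_j$ is opened, we form
\[
\Sigma_j=\mathrm{Id}+\sum_{i\in B_1\cup\cdots\cup B_{j-1}}z_iz_i^\top .
\]
We close $B_j$ as soon as $\sum_{i\in B_j}z_i^\top\Sigma_j^{-1}z_i\ge1/R$, or when the items run out. The eigenvalues of $\Sigma_j$ lie in $[1,N^{3}]$. So $O(L^2)$ bits suffice to evaluate the test with negligible error, which affects only the constants below. The scan takes time $\lesssim m$.

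A positive semidefinite matrix $V$ satisfies $\det(\mathrm{Id}+V)\ge1+\operatorname{tr}V$. Hence every block but the last multiplies $\det\Sigma_j$ by at least $1+1/R$, and
\[
b=O(RDL)\lesssim1 .
\]

A \emph{point} of a block $B$ is a vector $y=\sum_{i\in B}x_iy_i$ with integers $0\le x_i\le u_i$. Its weight $\wt(y)=\sum_ix_iw_i$ is its last coordinate divided by $\lambda_0$. We store points exactly, through the integers $\sum x_ic_i$, $\sum x_i\rho_i$ and $\wt(y)$. Let $Y_B=\sum_{i\in B}X_iy_i$, and let $t=30h$.

\begin{lemma}[moment matching for all tilts]\label{lem:moments}
For a block $B$ we can, in time $\lesssim|B|$, cut the regime into $O(|B|)$ intervals and compute for each interval a function $\nu\ge0$ on $L^{O_\gamma(1)}$ points of $B$, with the following property. For every $\lambda$ in the interval, the measure $\pi(y)=\nu(y)e^{-\lambda\wt(y)}/M_B(\lambda)$ and the distribution of $Y_B$ have the same mixed moments of degrees $0,\ldots,t$, up to negligible error.
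\end{lemma}
\begin{proof}
We work with the moments of $\bar y=y/N^2\in[-1,1]^D$. Scaling back multiplies errors by at most $N^{2t}$, so negligible errors stay negligible.

We first describe a \emph{reduction}. Its input is an interval $[\lambda_1,\lambda_1+\ell]$ and a function $\nu\ge0$ on $L^{O_\gamma(1)}$ points, all with $\ell\wt(y)\le1$. Consider the $\kappa=L^{O_\gamma(1)}$ features
\[
\bar y^\alpha\,(\ell\wt(y))^l,\qquad|\alpha|\le t,\quad0\le l\le L^2 .
\]
By Carath\'eodory's theorem, the masses $\nu(y)e^{-\lambda_1\wt(y)}$ can be replaced by non-negative masses on at most $\kappa$ of the points, preserving the weighted sum of every feature. To compute them, normalize the total mass to $1$ and round masses and features to $L^2$ bits. Then, in exact rational arithmetic, repeatedly move the masses along a linear dependence among the feature vectors until one mass vanishes. This takes time $L^{O_\gamma(1)}$.

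For $\lambda$ in the interval, $e^{-(\lambda-\lambda_1)\wt(y)}$ lies in $[1/e,1]$. It differs negligibly from its Taylor polynomial of degree $L^2$ in $\ell\wt(y)$, whose coefficients have absolute sum at most $e$. So for every such $\lambda$, the reduction changes each tilted moment by a negligible fraction of the total tilted mass.

Now build a balanced binary tree on $B$. At height $j$, cut the regime into $2^j$ intervals of length $\ell=2^{-j}\lambda_0/H$. A node of that height has at most $2^j$ items, so its points satisfy $\ell\wt(y)\le1$ by~\eqref{eq:item}. At a leaf $i$, build the function that is $1$ on $0,y_i,\ldots,u_iy_i$ by $O(L)$ doubling and increment steps, reducing after each. At an internal node, for each of its intervals, convolve the functions that its children hold for the enclosing interval, and reduce. Each height has $O(|B|)$ pairs of a node and an interval, so the time is $\lesssim|B|$.

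It remains to bound the error. Fix $\lambda$, and normalize the tilted masses at a node with item set $S$ by $M_S(\lambda)$. All exact moments are then at most $1$ in absolute value. By the binomial theorem, one convolution or doubling step multiplies the largest error by $O(2^t)$, as long as that error is at most $1$. There are $O(L)$ steps from a leaf to the root, so the final error is $2^{O(tL)}2^{-\Omega(L^2)}$, which is negligible.
\end{proof}

Fix $\lambda$ in the regime, and let $\nu_j$ and $\pi_j$ be given by Lemma~\ref{lem:moments} for $B_j$. We view them also as functions on the integers, by sending each point to its weight. We will use the following consequence of Bernstein's inequality, for independent centered variables $\xi_i$:
\begin{equation}\label{eq:bern}
\text{if }|\xi_i|\le s\text{ for all }i\text{ and }\sum_i\E\xi_i^2\le s^2,\text{ then }\E\Big(\sum_i\xi_i\Big)^t=O_\gamma(s^t).
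\end{equation}

\begin{lemma}[replacement]\label{lem:replace}
$\|k_E*\nu_1*\cdots*\nu_b-k_A\|_\lambda\le N^{-7}M_A(\lambda)$.
\end{lemma}
\begin{proof}
Write $\mu_j=\mu_{B_j}$. We must show that $|\sigma^\le|\le N^{-7}$ for
\[
\sigma=\mu_E*(\mu_1*\cdots*\mu_b-\pi_1*\cdots*\pi_b).
\]
We apply Lemma~\ref{lem:invert}. The support of $\sigma$ is contained in that of $k_W$, and the mass of each $\pi_j$ differs negligibly from $1$. Together with Lemma~\ref{lem:reserve}(a), this verifies all hypotheses except the bound on $\hat\sigma$.

Let $|\theta|\le T$. If $|\hat\mu_E(\theta)|$ is negligible, then so is $|\hat\sigma(\theta)|$. Otherwise take $\phi$ from Lemma~\ref{lem:reserve}(b). Replacing the blocks one at a time gives
\begin{equation}\label{eq:hybrid}
|\hat\sigma(\theta)|\le2\sum_{j=1}^b|\hat\mu_j(\theta)-\hat\pi_j(\theta)|\prod_{l<j}|\hat\mu_l(\theta)| .
\end{equation}
The largest direction $g$ of an item $i\in A\setminus E$ has $\|\theta g\|\ge v_i|\phi\cdot y_i|/2$. So Lemma~\ref{lem:item} gives $|\hat\mu_{\{i\}}(\theta)|\le\exp(-c_0(\phi\cdot z_i)^2)$. If the sum of $(\phi\cdot z_i)^2$ over the blocks before $B_j$ exceeds $L^2$, then the $j$-th term of~\eqref{eq:hybrid} is negligible.

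Otherwise $\phi^\top\Sigma_j\phi\le D+L^2=O(L^2)$. By Cauchy--Schwarz, $(\phi\cdot z_i)^2\le(\phi^\top\Sigma_j\phi)(z_i^\top\Sigma_j^{-1}z_i)$. We use this and the closing rule for all items of $B_j$ but the last. For the last item we use $|\phi\cdot z_i|\le1/R$. This gives $\sum_{i\in B_j}(\phi\cdot z_i)^2=O(L^2/R)$.

Let $\xi(y)=\phi\cdot(y-\E Y_{B_j})$. By~\eqref{eq:item}, $\xi(Y_{B_j})$ is a sum of independent centered terms of absolute value $O(L/R)$, with total variance at most $\sum_{i\in B_j} p_iu_i^2(\phi\cdot y_i)^2=O(L^4/R)$. Since $R^{t/2}\ge N^{15}$, \eqref{eq:bern} yields $\E\,\xi(Y_{B_j})^t\le N^{-14}$.

Every point $y$ of $B_j$ has $\theta\wt(y)\equiv\phi\cdot y\pmod1$. So $\ee(\theta\wt(y))$ equals $\ee(\xi(y))$ times a fixed number of modulus $1$. As $t$ is even, $\ee(\xi)$ differs from its Taylor polynomial of degree $t-1$ by $O(\xi^t)$. Both this polynomial and $\xi^t$ are polynomials in $y$ of degree at most $t$, with coefficients bounded by $N^{O(t)}$. By Lemma~\ref{lem:moments}, each has the same integral under $\pi_j$ as under the distribution of $Y_{B_j}$, up to negligible error. Hence $|\hat\mu_j(\theta)-\hat\pi_j(\theta)|=O(N^{-14})$. Summing in~\eqref{eq:hybrid} gives $|\hat\sigma(\theta)|\le N^{-10}$.
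\end{proof}

\subsection{Putting the pieces together}

\paragraph{The algorithm.}
Sort the items, form the classes, and compute the prefix products of $u_i+1$, from which each $\Pi$ can be read. Then do the following in every regime.
\begin{enumerate}
\item Find the reserve $E$ and the blocks, and apply Lemma~\ref{lem:moments} to every block.
\item Let $r=\lceil2\sum_{i\in E}p_i\rceil+10L$. Compute a $(1+\eps/3)$-sum approximation $K_E$ of $k_{E,r}$ by Lemma~\ref{lem:few}.
\item For each $\lambda$ in the grid, look up $\nu_1,\ldots,\nu_b$. Obtain $\nu_j'$ from $\nu_j$ by deleting each point that carries less than an $N^{-10}$ fraction of its tilted mass. Starting from $\Pi K_E$, convolve with $\nu_1',\ldots,\nu_b'$ in turn, and sparsify with parameter $\eps/(4b)$ after each convolution. Call the result $F_\lambda$.
\end{enumerate}
Finally, stitch all the functions $F_\lambda$ by Lemma~\ref{lem:stitch}.

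\paragraph{Correctness.}
Since $(1+\eps/3)e^{\eps/4}\le1+\eps$, the function $F_\lambda$ is a $(1+\eps)$-sum approximation of
\[
f=\Pi\,k_{E,r}*\nu_1'*\cdots*\nu_b' .
\]
The probability that more than $r$ items of $E$ have $X_i\ne0$ is at most $\exp((e-1)\sum_{i\in E}p_i-r)\le N^{-10}$. The points deleted in Step 3 number $\lesssim1$. So $f$ arises from $\Pi\,k_E*\nu_1*\cdots*\nu_b$ by deleting at most an $N^{-9}$ fraction of the tilted mass. Combining this with Lemmas~\ref{lem:replace} and~\ref{lem:regimes}(b) gives $\|f-k_W\|_\lambda\le N^{-4}M_W(\lambda)$. Thus $F_\lambda$ is a $\lambda$-approximation. The tilts form a complete set by Lemma~\ref{lem:regimes}(c), so the output is a $(1+O(\eps))$-sum approximation of $k_W$.

\paragraph{Time and space complexity.}
Step 1 takes time $\lesssim m$. Step 2 takes time $\lesssim m/\eps$, because $r\lesssim1$.

For Step 3 we bound the spread of $\nu'_j$. The last coordinate of $Y_{B_j}$ is a sum of at most $m$ independent terms in $[0,H]$. Let $\omega$ be its mean. By~\eqref{eq:bern} and Lemma~\ref{lem:moments},
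\[
\sum_y\pi_j(y)\,(\lambda_0\wt(y)-\omega)^t=O_\gamma\big((H\sqrt m)^t\big).
\]
A point of $\nu_j'$ has $N^{-10}/2\le\pi_j(y)\le2$, and hence $|\lambda_0\wt(y)-\omega|=O_\gamma(N^{10/t}H\sqrt m)\lesssim\sqrt m$. The value $\nu'_j(y)$ is proportional to $\pi_j(y)e^{\lambda\wt(y)}$, and $\lambda\le2\lambda_0$. It follows that $\spr(\nu_j')\lesssim\sqrt m$.

Spreads add, $b\lesssim1$, and $\spr(K_E)\lesssim1$. So every sparsified list in Step 3 has length $\lesssim\sqrt m/\eps$. As $|\nu_j'|\lesssim1$, one tilt takes time $\lesssim\sqrt m/\eps$, and the $O(\sqrt m)$ tilts of the grid take time $\lesssim m/\eps$.

By Lemma~\ref{lem:regimes}(a), all regimes and the stitching together take time $\lesssim n/\eps$. The space is bounded by the time. This proves Lemma~\ref{lem:main} and Theorem~\ref{thm:main}.

\section{The Algorithm for Counting Integer Knapsack Solutions}\label{sec:int}

Lemma~\ref{lem:main} already handles multiplicities that are polynomial in $n/\eps$. We reduce both parts of Theorem~\ref{thm:int} to this case, using two elementary facts. The second adapts a mapping argument of Dyer~\cite{Dyer}.

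\begin{lemma}\label{lem:round}
Consider an instance with at most $n$ items and a real $C\ge0$.
\emph{(a)} Raising $u_i$ to $u_i'$ multiplies $Z(C)$ by a factor between $1$ and $(u_i'+1)/(u_i+1)$.
\emph{(b)} $Z(C)\le3n\,Z((1-\frac1{4n})C)$.
\end{lemma}
\begin{proof}
Part (a) holds because the number of solutions with $x_i=x$ is non-increasing in $x$. For (b), a solution of weight above $(1-\frac1{4n})C$ has a coordinate with $x_iw_i\ge C/(2n)$. Replacing $x_i$ by $\lfloor x_i/2\rfloor$ lowers the weight by at least $C/(4n)$. Each vector arises in this way from at most $2n$ solutions.
\end{proof}

\subsection{All capacities}

Let $Q=\lceil n/\eps\rceil$. For each item with $u_i\ge2Q$, choose an integer $a$ with $Q\le(u_i+1)/2^a<2Q$, and raise $u_i+1$ to $2^aq$, where $q=\lceil(u_i+1)/2^a\rceil$. By Lemma~\ref{lem:round}(a), these changes together multiply every $Z(C)$ by at most $(1+1/Q)^n=1+O(\eps)$.

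Now write the lowest $a$ bits of $x_i$ as separate variables. The item becomes $a$ items of multiplicity $1$ with weights $w_i,2w_i,\ldots,2^{a-1}w_i$, and one item of multiplicity $q-1$ with weight $2^aw_i$. This does not change $Z$. The new instance has $n'=O(n\log(U+1))$ items, each of multiplicity below $2Q$, so $N=O_\gamma((n'/\eps)^2)$. Lemma~\ref{lem:main} takes $O_\gamma((n'/\eps)^{1+O(\gamma)})$ time on it, which proves the first part of Theorem~\ref{thm:int}.

\subsection{One capacity}

\paragraph{The algorithm.}
Cap each $u_i$ at $\lfloor C/w_i\rfloor$ and discard the items with $u_i=0$. This does not change $Z(C)$. Let
\[
Q=\lceil48n^3/\eps\rceil,\qquad s_i=\lfloor u_i/Q\rfloor+1,\qquad q_i=\lceil(u_i+1)/s_i\rceil\le Q .
\]
Let $Z''$ count the solutions of the instance with weights $s_iw_i$ and multiplicities $q_i-1$. We approximate $Z''(C)$ by Lemma~\ref{lem:main} and multiply the result by $\prod_is_i$.

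\paragraph{Correctness.}
Let $Z'$ count the solutions with weights $w_i$ and multiplicities $s_iq_i-1$. Note that $u_i+1\le s_iq_i\le(1+1/Q)(u_i+1)$. Rounding each $x_i$ down to a multiple of $s_i$ lowers the weight by at most $\Delta=\sum_i(s_i-1)w_i$. With Lemma~\ref{lem:round}(a), this gives
\[
Z(C)\le Z'(C)\le Z''(C)\prod_is_i\le Z'(C+\Delta)\le(1+\eps)Z(C+\Delta).
\]
It remains to show that $Z(C+\Delta)\le(1+\eps)Z(C)$. Assume $\Delta>0$. Among the items with $u_j\ge Q$, choose one that maximizes $u_jw_j$. Put $\beta=1/(8n)$. Then $\Delta\le nu_jw_j/Q\le\beta C$, and $a=\lceil\Delta/w_j\rceil$ is at most $2nu_j/Q$.

Let $Y$ be the function $Z$ of the instance without item $j$. Subtracting $a$ from $x_j$ maps the solutions for capacity $C+\Delta$ with $x_j\ge a$ injectively to solutions for capacity $C$. Hence, by Lemma~\ref{lem:round}(b),
\[
Z(C+\Delta)-Z(C)\le a\,Y((1+\beta)C)\le3na\,Y((1-\beta)C).
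\]
On the other hand $u_jw_j\le C$, so the values $x_j\le\beta u_j$ alone give $Z(C)\ge\beta u_j\,Y((1-\beta)C)$. The relative difference is therefore at most $3na/(\beta u_j)\le48n^3/Q\le\eps$.

\paragraph{Time and space complexity.}
The reduction takes $O(n)$ arithmetic operations. The new instance has at most $n$ items and $N=O_\gamma(n^4/\eps)$, so Lemma~\ref{lem:main} takes $O_\gamma((n/\eps)^{1+O(\gamma)})$ time and space. Rescaling $\gamma$ and $\eps$ completes the proof of Theorem~\ref{thm:int}.

\end{document}
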